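\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Limit laws and asymptotic independence\\ on Wiener chaos of unbounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Limits in law of multiple Wiener-It\^o integrals of bounded order are known to be Gaussian polynomials. We remove the bound on the order and show that the tail of the limit takes over its role. Let $(F_k,k\geq1)$ be multiple integrals of arbitrary orders which converge, with all their moments, to a random variable $U$ such that $P(|U|>x)\leq Ce^{-cx^a}$. We prove that the law of $U$ is a mixture of weighted homogeneous Gaussian polynomials of degree at most $2/a$. Conversely, every such mixture is reached by polynomials that lie asymptotically in their top chaos, so the description is exact for this class. We also identify the joint limits with sequences whose Malliavin energy is small compared with the order. Finally, we show that an upper bound on one moment implies normal approximation: every normalized multiple integral $F$ of order $q$ is within $C\sqrt{\log 2q}\,\|F\|_p/p$ of $N(0,1)$ in total variation, for every even $p\geq4$, with $C$ absolute. We give applications to Gamma limits and to spherical harmonics.
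\end{abstract}

{\bf 2010 AMS Classification Numbers:} 60F05, 60G15, 60H05, 60H07.

\section{Introduction}

Two basic questions about a sequence of multiple stochastic integrals are which laws it can converge to, and from which other sequences it becomes independent. For Gaussian limits, the first is answered by the Fourth Moment Theorem \cite{NuPe,PeTu} and its quantitative form \cite{NP1}. For the second, Tudor \cite{T}, extending an idea of Pimentel \cite{Pi}, developed a Stein-Malliavin bound for the distance to a product law. He deduced that an asymptotically Gaussian sequence in a fixed chaos decouples from very general sequences.

More recently, all limits of bounded order have been identified. Herry, Malicet and Poly \cite{HMP} proved that they are polynomials in independent Gaussian variables; related regularity lemmas are in \cite{DS,J}. Assaad \cite{A} showed that the limits from the $q$th chaos are exactly the Hermite expansions of weighted degree $q$, and that an exponential moment reduces their ordinary degree to two. These arguments proceed by induction on the order. They give no information when the order tends to infinity, a regime mentioned as a difficulty in \cite{HMP2}. Some estimates are uniform in the order, such as the fourth moment bound of \cite{NP1} and the moment comparisons of \cite{Ga}, but they compare with the Gaussian law only. We know of no description of the other limits.

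Our purpose is to give such a description for all limits with stretched exponential tails. Let $F_k$ be a multiple integral of order $q_k$, with no restriction on $q_k$. Suppose that $(F_k)$ is bounded in every $L^p(\Omega)$ and converges in law to $U$, where
\begin{equation}\label{tail}
P(|U|>x)\leq Ce^{-cx^a},\qquad x>0,
\end{equation}
for some $a,c,C>0$. We prove the following facts.
\begin{itemize}
\item The law of $U$ is a mixture of laws of weighted homogeneous Gaussian polynomials of degree at most $2/a$. By hypercontractivity, a bound on the degree implies a bound on the tail. Our result is a converse.
\item Every such mixture with finite moments is a limit, if we allow $F_k$ to be a polynomial of degree $q_k$ whose chaos expansion concentrates on orders $(1-o(1))q_k$. The first statement holds for these sequences too, so we obtain a necessary and sufficient condition.
\item A sequence $\mathbb{Y}_k$ with $\E\|D\mathbb{Y}_k\|^2=o(q_k)$ can depend on $F_k$, in the limit, only through the mixing variable.
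\item A centered Gamma law is a limit if and only if its shape parameter is a half-integer. No Poisson law and no nonzero bounded law is a limit.
\end{itemize}
In the Gaussian case we also prove an inequality. If $F$ has order $q$ and variance one, then
\begin{equation}\label{intro}
d_{TV}(F,N(0,1))\leq C\sqrt{\log 2q}\ \frac{\|F\|_p}{p},\qquad p=4,6,\ldots,
\end{equation}
with $C$ absolute. The Fourth Moment Theorem needs the exact limit of a moment, whereas (\ref{intro}) needs only a crude upper bound on one moment.

The idea is to evaluate $F_k$ at complex Gaussian vectors. This gives a Bernstein inequality whose constant \emph{decreases} with $p$, and which forbids the derivatives of $F_k$ to correlate with products of many factors. We then resample a fraction of order $1/q_k$ of the noise. Conditionally on the rest, $F_k$ has essentially bounded order, and the Bernstein inequality bounds the degree of its limit. One point remains open. For sequences lying exactly in one chaos, we do not know whether non-trivial mixtures are needed. Inequality (\ref{intro}) excludes them in degree one, under a logarithmic condition.

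Section 2 contains the Bernstein inequality and the proof of (\ref{intro}). The main result is stated in Section 3 and proved in Section 4. Section 5 gives applications. The notation and the standard tools are collected in Section 6.

\section{Complex Gaussian vectors and normal approximation}

We write $\cH_q$ for the $q$th Wiener chaos and $\cP_q=\cH_0\oplus\cdots\oplus\cH_q$. For an integer $\ell\geq0$, put
\begin{equation}\label{kappa}
\kappa_\ell(F)=\inf_{p\in\{4,6,8,\ldots\}}\frac{\|F\|_p}{p^{(\ell+1)/2}}.
\end{equation}
An element of $\cP_q$ is the limit in every $L^p(\Omega)$, together with its derivatives, of its conditional expectations given finitely many coordinates. In the proofs of this section we therefore assume that $F$ is a polynomial on $\R^n$. We denote by $X,X_1,X_2,\ldots$ independent standard Gaussian vectors in $\R^n$, and by $C$ an absolute constant which may change from line to line.

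\subsection{The method}

\begin{lemma}\label{rot}
Let $\Phi:\R^n\to\R^N$ be a polynomial of degree at most $q$. Let $a_0,\ldots,a_m\in\C$ satisfy $\sum a_i^2=1$, and put $A=\sum|a_i|^2$. Then, for every even $p$,
\[
\|\Phi(a_0X+a_1X_1+\cdots+a_mX_m)\|_p\leq A^{q/2}\|\Phi(X)\|_p .
\]
\end{lemma}

\begin{proof}
Let $\Xi=a_0X+\cdots+a_mX_m$. For $u,u'\in\R^n$,
\[
\E\left[e^{u\cdot\Xi-|u|^2/2}\,e^{u'\cdot\overline{\Xi}-|u'|^2/2}\right]=e^{A\,u\cdot u'}.
\]
Comparing coefficients gives $\E[h_\alpha(\Xi)\overline{h_\beta(\Xi)}]=A^{|\alpha|}1_{\alpha=\beta}$ for the Hermite basis. Since $A\geq1$, this proves the case $p=2$. For the general case, apply it to $\Phi^{\otimes p/2}$, which has degree at most $qp/2$ and norm $|\Phi|^{p/2}$.
\end{proof}

For $f\in H^{\odot m}$ and $1\leq j\leq m$, define
\[
\|f\|_{(j)}=\sup\Big\{\langle f,u_1\otimes\cdots\otimes u_j\rangle:\ u_i\in H^{\otimes m_i},\ \|u_i\|\leq1,\ m_i\geq1,\ \textstyle\sum m_i=m\Big\},
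\]
and set $\|f\|_{(j)}=0$ if $j>m$. The lower bound in Lata{\l}a's theorem \cite[Theorem 1]{La} gives a constant $c_m>0$ such that, for $H=\R^n$ and $p\geq2$,
\begin{equation}\label{latala}
\|\langle f,X_1\otimes\cdots\otimes X_m\rangle\|_p\geq c_m\,p^{j/2}\|f\|_{(j)} .
\end{equation}

\begin{prop}\label{bern}
For every $m\geq1$ there is $C_m<\infty$ such that, for all $q,j\geq1$, all $F\in\cP_q$ and all even $p$,
\[
\big\|\,\|D^mF\|_{(j)}\big\|_p\leq C_m\,q^{m/2}\,p^{-j/2}\,\|F\|_p .
\]
\end{prop}

\begin{proof}
We may assume $j\leq m\leq q$. Let $z\in\C^m$ with $|z_i|\leq(2q)^{-1/2}$ for all $i$. Then $|\sum z_i^2|\leq1/2$, so $a_0(z)=(1-\sum z_i^2)^{1/2}$ is holomorphic near this polydisc. Moreover, $|a_0|^2+\sum|z_i|^2\leq1+m/q$. By Lemma \ref{rot}, the function
\[
\Psi(z)=F\big(a_0(z)X+z_1X_1+\cdots+z_mX_m\big)
\]
satisfies $\|\Psi(z)\|_p\leq e^{m/2}\|F\|_p$. Since $a_0$ is even in each variable,
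\[
\partial_{z_1}\cdots\partial_{z_m}\Psi(0)=\langle D^mF(X),X_1\otimes\cdots\otimes X_m\rangle .
\]
By Cauchy's formula, the $L^p$ norm of this variable is at most $(2eq)^{m/2}\|F\|_p$. Apply (\ref{latala}) conditionally on $X$.
\end{proof}

\begin{remark}
The case $m=1$ is the Gaussian Bernstein-Markov inequality, for which we refer to \cite{EI,Ko,CCLZ}. Complex rotations and Cauchy's formula are used for it in \cite{CCLZ}, and the same complex Gaussian vectors appear in \cite{Ga}. What matters here is the factor $p^{-j/2}$ for all $m$ and $j$.
\end{remark}

Let $\zeta$ be a complex Gaussian vector with density $\pi^{-n}e^{-|z|^2}$ on $\C^n$.

\begin{lemma}\label{hol}
If $g:\C^n\to\C^N$ is a holomorphic polynomial, $u$ is a unit vector and $p\geq4$, then
\[
\|\partial_ug(\zeta)\|_2\leq4p^{-1/2}\|g(\zeta)\|_p .
\]
\end{lemma}

\begin{proof}
The density of $\zeta+b$ with respect to the law of $\zeta$ has $L^2$ norm $e^{|b|^2}$. By the Cauchy-Schwarz inequality, $\|g(\zeta+b)\|_{p/2}\leq e^{2|b|^2/p}\|g(\zeta)\|_p$. Apply Cauchy's formula to $\lambda\mapsto g(\zeta+\lambda u)$ on the circle $|\lambda|=\sqrt p/2$.
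\end{proof}

\subsection{Stein-Malliavin bounds from a single moment}

\begin{theorem}\label{one}
Let $q\geq1$ and $F\in\cH_q$ with $\E F^2=1$. Then
\[
\E\left|1-\frac{\|DF\|^2}{q}\right|\leq C\sqrt{\log 2q}\ \kappa_1(F),
\]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Put $\Phi=\nabla F/\sqrt q$ and $\Gamma=|\Phi|^2$. The components of $\Phi$ belong to $\cH_{q-1}$. Proposition \ref{bern} gives, for every even $p$,
\begin{equation}\label{phi}
\|\Phi\|_p\leq Cp^{-1/2}\|F\|_p .
\end{equation}
Fix an even $p\geq4$.

\medskip
\noindent{\bf Step 1.} For $t>0$ and $x\in\R^n$, put $v=e^{2t}-1$ and
\[
g_x(z)=e^{-(q-1)t}\,\Phi(x+\sqrt v\,z),\qquad z\in\C^n .
\]
We have $P_tD^j\Phi=e^{-(q-1-j)t}D^j\Phi$. Hence (\ref{square}) and Taylor's formula yield
\begin{equation}\label{rep}
P_t\Gamma(x)=e^{-2(q-1)t}\sum_{j\geq0}\frac{v^j}{j!}\|D^j\Phi(x)\|^2=\E|g_x(\zeta)|^2 .
\end{equation}
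Take $\zeta$ independent of $X$. The vector $X+\sqrt v\,\zeta$ has the form considered in Lemma \ref{rot}, with coefficients $1,\sqrt{v/2},i\sqrt{v/2}$ and $A=e^{2t}$. Therefore
\begin{equation}\label{gp}
\E|g_X(\zeta)|^p\leq\|\Phi\|_p^p .
\end{equation}

\medskip
\noindent{\bf Step 2.} Differentiate (\ref{rep}) in a real unit direction $u$. By Lemma \ref{hol},
\[
|\partial_uP_t\Gamma(x)|\leq\frac2{\sqrt v}\|\partial_ug_x(\zeta)\|_2\|g_x(\zeta)\|_2\leq\frac8{\sqrt{pv}}\|g_x(\zeta)\|_p\,(P_t\Gamma(x))^{1/2}.
\]
The right-hand side does not depend on $u$, so it bounds $|\nabla P_t\Gamma(x)|$. By H\"older's inequality, (\ref{gp}) and (\ref{phi}),
\[
\|\nabla P_t\Gamma\|_2\leq\frac8{\sqrt{pv}}\|\Phi\|_p\|\Phi\|_4\leq\frac C{\sqrt v}\,\|F\|_4\frac{\|F\|_p}{p}.
\]
Since $\Gamma\in\cP_{2q}$, we have
\[
\Var\Gamma\leq e^4\Var(P_{1/q}\Gamma)=2e^4\int_{1/q}^\infty\|\nabla P_t\Gamma\|_2^2\,dt .
\]
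Also $\int_{1/q}^\infty(e^{2t}-1)^{-1}dt\leq\log2q$. We obtain
\[
\sqrt{\Var\Gamma}\leq C\sqrt{\log2q}\,\|F\|_4\frac{\|F\|_p}{p}.
\]
This homogeneous inequality extends to every $F\in\cH_q$ by approximation.

\medskip
\noindent{\bf Step 3.} Put $\eps=\sqrt{\log2q}\,\kappa_1(F)$. Since $\E\Gamma=1$, Step 2 gives $\|\Gamma-1\|_2\leq C\eps\|F\|_4$. Integration by parts gives
\[
\E F^4=3\E[F^2\Gamma]\leq3+C\eps\|F\|_4^3 .
\]
If $\eps\leq1$, then $\|F\|_4$ is bounded by an absolute constant, and the result follows. If $\eps>1$, use $\E|1-\Gamma|\leq2$.
\end{proof}

We combine this with two known bounds. Let $Z\sim N(0,1)$, let $F\in\mathbb{D}^{1,2}$ be centered, and let $\mathbb{Y}=(Y_1,\ldots,Y_d)$ have components in $\mathbb{D}^{1,2}$. Write $\rho=\E|1-\langle D(-L)^{-1}F,DF\rangle|$. If $F\in\cH_q$, then $d_{TV}(F,Z)\leq2\rho$ by \cite{NP1}. By \cite[Theorem 1]{T},
\[
d_W\big(P_{(F,\mathbb{Y})},P_Z\otimes P_{\mathbb{Y}}\big)\leq C\Big(\rho+\sum_{j=1}^d\E|\langle D(-L)^{-1}F,DY_j\rangle|\Big).
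\]
For $F\in\cH_q$ with $\E F^2=1$ we have $D(-L)^{-1}F=DF/q$ and $\E\|DF\|^2=q$, which gives the following.

\begin{corollary}\label{cor1}
Under the assumptions of Theorem \ref{one}, inequality (\ref{intro}) holds, and
\[
d_W\big(P_{(F,\mathbb{Y})},P_Z\otimes P_{\mathbb{Y}}\big)\leq C\Big(\sqrt{\log2q}\ \kappa_1(F)+\sum_{j=1}^d\sqrt{\E\|DY_j\|^2/q}\,\Big).
\]
\end{corollary}

\section{Limit laws on Wiener chaos of unbounded order}

\subsection{Preliminary tools}

We first define the limit laws. Let $N=(N_i,i\geq1)$ be independent standard Gaussian variables. For weights $w_i\geq0$ and a multi-index $\alpha$, write $\alpha\cdot w=\sum\alpha_iw_i$. We denote by $\cC_\ell$ the set of laws of the variables
\begin{equation}\label{Q}
Q=\sum_{|\alpha|\leq\ell,\ \alpha\cdot w=1}c_\alpha h_\alpha(N),\qquad\sum c_\alpha^2<\infty,
\end{equation}
over all choices of weights and coefficients. We call $Q$ a \emph{weighted homogeneous Gaussian polynomial} of degree at most $\ell$. Thus $\cC_0=\{\delta_0\}$, and $\cC_1$ consists of the centered Gaussian laws. A \emph{mixture} of laws of $\cC_\ell$ is a measure $\E\nu$, where $\nu$ is a random probability measure that belongs to $\cC_\ell$ almost surely.

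Next we define the sequences. We say that $F_k\in\cP_{q_k}$, with $q_k\geq1$, is \emph{asymptotically pure} if
\begin{equation}\label{pure}
\sup_k\|F_k\|_2<\infty\qquad\mbox{and}\qquad\|F_k+q_k^{-1}LF_k\|_2\to_{k\to\infty}0 .
\end{equation}
Every $L^2$-bounded sequence of multiple integrals $F_k\in\cH_{q_k}$ is asymptotically pure, because $LF_k=-q_kF_k$.

We will use the Fourth Moment Theorem in the following form.

\begin{theorem}[\cite{NuPe,PeTu}]\label{4mom}
Fix $r_1,\ldots,r_n\geq1$ and let $G_{i,k}=I_{r_i}(g_{i,k})$. Assume that $\E[G_{i,k}G_{j,k}]\to1_{i=j}$ and that $\|g_{i,k}\otimes_cg_{i,k}\|\to0$ for $1\leq c<r_i$. Then $(G_{1,k},\ldots,G_{n,k})$ converges in law to $(N_1,\ldots,N_n)$.
\end{theorem}

\subsection{Main result}

\begin{theorem}\label{main}
Let $\ell\geq0$ be an integer.
\begin{enumerate}
\item Let $F_k\in\cP_{q_k}$ be an asymptotically pure sequence such that
\begin{equation}\label{H}
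\kappa_\ell(F_k)\to_{k\to\infty}0 .
\end{equation}
Let $\mathbb{Y}_k$ be $d$-dimensional random vectors with components in $\mathbb{D}^{1,2}$ such that
\begin{equation}\label{slow}
\E\|D\mathbb{Y}_k\|^2=o(q_k).
\end{equation}
Assume that $(F_k,\mathbb{Y}_k)$ converges in law to $(U,\mathbb{V})$. Then there is a random probability measure $\nu\in\cC_\ell$, defined jointly with a copy of $\mathbb{V}$, such that
\begin{equation}\label{joint}
\E[\varphi(U)\psi(\mathbb{V})]=\E[\nu(\varphi)\psi(\mathbb{V})]
\end{equation}
for all bounded continuous $\varphi$ and $\psi$. In particular, $P_U$ is a mixture of laws of $\cC_\ell$.
\item Conversely, let $\mu$ be a mixture of laws of $\cC_\ell$ with finite moments of all orders. Then there is an asymptotically pure sequence which satisfies (\ref{H}) and converges to $\mu$ in law and in all moments.
\end{enumerate}
\end{theorem}

We add some comments on the statement.
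\begin{itemize}
\item No relation is required between the order $q_k$, the exponent $p$ realizing (\ref{H}), and the number of coordinates on which $F_k$ depends.
\item If $q_k\leq\ell$ for all $k$, then (\ref{H}) follows from hypercontractivity. In general, (\ref{H}) is the substitute for a bound on the order.
\item One may take $\mathbb{Y}_k=0$. If $q_k\to\infty$, condition (\ref{slow}) holds for every sequence bounded in $\mathbb{D}^{1,2}$, and no uncorrelation assumption is needed. For bounded $q_k$ the condition is restrictive, and the results of \cite{T} are complementary to ours.
\item If $P_U$ can be written as a mixture of laws of $\cC_\ell$ only in the trivial way, then $U$ and $\mathbb{V}$ are independent. Section 5.2 gives an example.
\end{itemize}

When moments converge, (\ref{H}) can be read on the limit.

\begin{corollary}\label{cor2}
Let $U$ satisfy (\ref{tail}) and put $\ell=\lfloor2/a\rfloor$. The following are equivalent.
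\begin{enumerate}
\item $U$ is the limit in law of an asymptotically pure sequence that is bounded in every $L^p(\Omega)$.
\item $P_U$ is a mixture of laws of $\cC_\ell$.
\end{enumerate}
Every sequence as in point 1 satisfies (\ref{H}).
\end{corollary}

\begin{proof}
By (\ref{tail}), $\|U\|_p=O(p^{1/a})$. Since $1/a<(\ell+1)/2$, we get $\kappa_\ell(U)=0$. For a sequence as in point 1, $\|F_k\|_p\to\|U\|_p$ for every $p$, so $\limsup_k\kappa_\ell(F_k)\leq\kappa_\ell(U)=0$. Apply Theorem \ref{main}.
\end{proof}

\section{Proof of the main result}

We first describe the limits of bounded order in a form that detects the norms $\|\cdot\|_{(j)}$. We deduce a criterion for a polynomial to be close to $\cC_\ell$, and we then check this criterion conditionally on most of the noise. We use the Fortet-Mourier distance
\[
d_{FM}(\mu,\mu')=\sup\{|\mu(\varphi)-\mu'(\varphi)|:\ \|\varphi\|_\infty\leq1,\ \|\varphi\|_{Lip}\leq1\}.
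\]

\subsection{A key lemma}

The representation below is essentially that of \cite{HMP,A}. We include a proof because we need its precise form.

Fix a free ultrafilter $\cU$ on the integers. Let $\bH_m$ be the Hilbert space of bounded sequences $G=[G_k]$ in $\cH_m$, with scalar product $\lim_\cU\E[G_kG_k']$ and with null sequences identified with zero. Put $\bH=\bigoplus_{m\geq0}\bH_m$. The Wick product $I_a(f)\diamond I_b(g)=I_{a+b}(f\widetilde\otimes g)$ induces bounded bilinear maps $\bH_a\times\bH_b\to\bH_{a+b}$.

For $m\geq1$, let $\bG_m\subset\bH_m$ be the orthogonal complement of all the products $\bH_a\diamond\bH_{m-a}$, $1\leq a<m$. Let $\widehat W$ be an isonormal process over $\bG=\bigoplus_{m\geq1}\bG_m$, with multiple integrals $\widehat I_j$.

\begin{lemma}\label{key}
There is a unitary map $\Lambda$ from the square integrable functionals of $\widehat W$ onto $\bH$ such that $\Lambda1=1$ and
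\[
\Lambda\widehat I_j(G^1\widetilde\otimes\cdots\widetilde\otimes G^j)=G^1\diamond\cdots\diamond G^j\qquad\mbox{for }G^i\in\bG_{r_i}.
\]
Let $G_k=\sum_{m=0}^MI_m(g_{m,k})$ be bounded in $L^2(\Omega)$, and put $G=[G_k]$. Then:
\begin{enumerate}
\item $G_k$ converges in law along $\cU$ to $\Lambda^{-1}G$.
\item If $\lim_\cU\|g_{m,k}\|_{(\ell+1)}=0$ for $1\leq m\leq M$, then $\Lambda^{-1}G$ has degree at most $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
All limits are taken along $\cU$. We will use the identity
\begin{equation}\label{dual}
\E\big[I_m(g)\,\big(I_{m_1}(u_1)\diamond\cdots\diamond I_{m_j}(u_j)\big)\big]=m!\,\langle g,u_1\otimes\cdots\otimes u_j\rangle,
\end{equation}
valid when $\sum m_i=m$. With $j=2$ it shows that $[I_m(g_k)]\in\bG_m$ if and only if $\|g_k\|_{(2)}\to0$. In that case, for every bounded sequence of kernels $g_k'$,
\begin{equation}\label{contr}
\|g_k\otimes_cg_k'\|\leq\|g_k\|_{(2)}\|g_k'\|\to0\qquad\mbox{if }1\leq c<m .
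\end{equation}

Choose an orthonormal basis of each $\bG_m$. Take finitely many of these vectors, $G^i=[G^i_k]\in\bG_{r_i}$. By (\ref{contr}) and Theorem \ref{4mom}, the vector $(G^i_k)_i$ converges in law to a standard Gaussian vector. Its moments converge by hypercontractivity.

Write $G_k^{\diamond\alpha}$ for the Wick monomials in these variables, and expand $G^i_k\cdot G_k^{\diamond\alpha}$ by the product formula. The empty matching gives $G_k^{\diamond(\alpha+e_i)}$. The matchings that pair all slots of $G^i_k$ with all slots of a single factor $G^j_k$ give $\E[G^i_kG^j_k]$ times the Wick product of the other factors. Every other matching joins $G^i_k$ to some factor through a number of slots that is positive and smaller than the order of one of the two. Its contribution tends to zero by (\ref{contr}). Thus, in $L^2(\Omega)$,
\[
G^i_k\cdot G_k^{\diamond\alpha}=G_k^{\diamond(\alpha+e_i)}+\alpha_i\,G_k^{\diamond(\alpha-e_i)}+o(1).
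\]
This is the recursion for the Hermite polynomials. By induction and hypercontractivity,
\begin{equation}\label{herm}
\big\|G_k^{\diamond\alpha}/\sqrt{\alpha!}-h_\alpha\big((G^i_k)_i\big)\big\|_2\to0 .
\end{equation}

It follows that the monomials $G^{\diamond\alpha}/\sqrt{\alpha!}$ are orthonormal in $\bH$. They span $\bH_m$, by induction on $m$, since $\bH_m$ is spanned by $\bG_m$ and by products of elements of lower order. We define $\Lambda$ by sending $h_\alpha\big((\widehat W(G^i))_i\big)$ to $G^{\diamond\alpha}/\sqrt{\alpha!}$.

Point 1 follows from (\ref{herm}) for finite expansions, and in general by approximation in $L^2$. For point 2, a monomial with $|\alpha|>\ell$ is a Wick product of $\ell+1$ factors of positive order. By (\ref{dual}), it is orthogonal to $G$.
\end{proof}

\subsection{Polynomials of bounded degree}

For $Q=\sum_{|\alpha|\leq\ell}c_\alpha h_\alpha(N)$ and weights $w_i\in[0,2]$, put
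\[
\Delta(Q,w)=\sum_\alpha c_\alpha^2(\alpha\cdot w-1)^2 .
\]

\begin{prop}\label{closed}
For all $\ell\geq0$ and $R,\eps>0$ there is $\eta>0$ such that $\|Q\|_2\leq R$ and $\Delta(Q,w)\leq\eta$ imply $d_{FM}(P_Q,\cC_\ell)\leq\eps$. Moreover, $\cC_\ell$ is closed for convergence in law.
\end{prop}

\begin{proof}
Let $(Q_k)$ be bounded in $L^2(\Omega)$, of degree at most $\ell$, with $\Delta(Q_k,w^{(k)})\to0$. We show that its limit in law along $\cU$ belongs to $\cC_\ell$. This proves the first assertion, by contradiction. It also proves the second, because a tight sequence of bounded degree is bounded in $L^2(\Omega)$, and the weights that occur in (\ref{Q}) are at most one.

Realize $N_i$ as the image under $W$ of an orthonormal basis of $H$. Define $B_kh_\alpha=(\alpha\cdot w^{(k)})h_\alpha$. On $\cH_m$ this operator is nonnegative, self-adjoint, and has norm at most $2m$. It is a derivation for $\diamond$, since $h_\alpha\diamond h_\beta$ is a multiple of $h_{\alpha+\beta}$. The induced operator $B$ on the spaces $\bH_m$ has the same properties. Being a derivation, it preserves the closed span of the products. Being self-adjoint, it therefore preserves $\bG_m$.

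By assumption, $B[Q_k]=[Q_k]$. In particular $[Q_k]$ has no constant term, and we can write
\[
\Lambda^{-1}[Q_k]=\sum_{j=1}^\ell\widehat I_j(u_j),\qquad u_j\in(\bG_1\oplus\cdots\oplus\bG_\ell)^{\odot j}.
\]
By the derivation property, $B$ acts on $u_j$ as the sum of its actions on the $j$ slots. After complexification, this gives
\begin{equation}\label{eig}
(e^{itB})^{\otimes j}u_j=e^{it}u_j,\qquad t\in\R .
\end{equation}

Let $S$ be the nonnegative trace class operator with kernel $\sum_ju_j\otimes_{j-1}u_j$. By (\ref{eig}), $S$ commutes with $e^{itB}$, hence with $B$. Its eigenspaces for nonzero eigenvalues are finite-dimensional and invariant under $B$. So the closure $E$ of its range has a finite or countable orthonormal basis of eigenvectors of $B$, with eigenvalues $w_i\geq0$. Each $u_j$ lies in $E^{\odot j}$. In this basis, (\ref{eig}) says that only multi-indices with $\alpha\cdot w=1$ occur. Thus $\Lambda^{-1}[Q_k]$ has the form (\ref{Q}), and Lemma \ref{key} concludes the proof.
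\end{proof}

In the next statement it is essential that $\eta$ does not depend on $T$.

\begin{prop}\label{crit}
Let $\ell,R,\eps,\eta$ be as in Proposition \ref{closed}. For every integer $T\geq1$ there is $\delta>0$ with the following property. If $G=\sum_{m=0}^{2T}I_m(g_m)$ satisfies
\[
\|G\|_2\leq R,\qquad\|G+T^{-1}LG\|_2^2\leq\eta,\qquad\max_{1\leq m\leq2T}\|g_m\|_{(\ell+1)}\leq\delta,
\]
then $d_{FM}(P_G,\cC_\ell)\leq2\eps$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples $G_k$ with $\delta=1/k$. By Lemma \ref{key}, they converge in law along $\cU$ to
\[
Q=\sum_{|\alpha|\leq\ell}c_\alpha h_\alpha(N),
\]
where $N_i$ corresponds to a basis vector of some $\bG_{r_i}$ with $r_i\leq2T$. Moreover,
\[
\sum_{\alpha\cdot r=m}c_\alpha^2=\lim_\cU\|J_mG_k\|_2^2 .
\]
With $w_i=r_i/T$, we get $\|Q\|_2\leq R$ and $\Delta(Q,w)\leq\eta$. Hence $d_{FM}(P_Q,\cC_\ell)\leq\eps$, which is a contradiction.
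\end{proof}

\subsection{Proof of Theorem \ref{main}, point 1}

By passing to a subsequence, we may assume that $q_k$ is constant or tends to infinity. Let $R_0\geq1$ bound the norms $\|F_k\|_2$, and let $W'$ be an independent copy of $W$. For an integer $1\leq T\leq q_k$, put
\[
s=T/q_k,\qquad W^s=\sqrt{1-s}\,W+\sqrt s\,W' .
\]
Let $\nu_{k,T}$ be the conditional law of $F_k(W^s)$ given $W$. A prime indicates an operation with respect to $W'$.

\medskip
\noindent{\bf Step 1. The conditional kernels.} By Stroock's formula,
\[
F_k(W^s)=\sum_{m\geq0}I_m'(g_{m,k}),\qquad g_{m,k}=\frac{s^{m/2}}{m!}\,\E'\big[(D^mF_k)(W^s)\big].
\]
Jensen's inequality and Proposition \ref{bern} give, for $m\geq1$,
\begin{equation}\label{small}
\E\|g_{m,k}\|_{(\ell+1)}\leq C_m(sq_k)^{m/2}\kappa_\ell(F_k)=C_mT^{m/2}\kappa_\ell(F_k).
\end{equation}
For fixed $m$ and $T$, this tends to zero by (\ref{H}).

\medskip
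\noindent{\bf Step 2. The conditional order.} The formula for $g_{m,k}$ also gives
\[
\E\,I_m'(g_{m,k})^2=\sum_{n=m}^{q_k}\binom nms^m(1-s)^{n-m}\|J_nF_k\|_2^2 .
\]
Define
\[
\Delta_k=\sum_{m\geq0}(1-m/T)^2\,\E'I_m'(g_{m,k})^2 .
\]
The binomial law has mean $ns=Tn/q_k$ and variance $ns(1-s)\leq T(1-s)$. Therefore
\begin{equation}\label{defect}
\E\Delta_k\leq\|F_k+q_k^{-1}LF_k\|_2^2+R_0^2\,\frac{1-s}{T}.
\end{equation}
Put $G_k=\sum_{m\leq2T}I_m'(g_{m,k})$. Since $(1-m/T)^2\geq1$ for $m>2T$, we have
\begin{equation}\label{trunc}
\E'|F_k(W^s)-G_k|^2\leq\Delta_k,\qquad\E'|G_k+T^{-1}L'G_k|^2\leq\Delta_k .
\end{equation}

\medskip
\noindent{\bf Step 3. The conditional law.} Fix $\eps>0$ and put $R=R_0/\sqrt\eps$. Take $\eta\leq\eps^2$ as in Proposition \ref{closed}. If $q_k$ is constant, choose $T=q_k$, so that $s=1$. If $q_k\to\infty$, choose a fixed $T\geq2R_0^2/(\eta\eps)$. In both cases, (\ref{pure}) and (\ref{defect}) give $\E\Delta_k\leq\eta\eps$ for large $k$.

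Let $\delta$ be given by Proposition \ref{crit} for this $T$. By Markov's inequality and (\ref{small}), for large $k$ the three inequalities
\[
\E'G_k^2\leq R^2,\qquad\Delta_k\leq\eta,\qquad\max_{1\leq m\leq2T}\|g_{m,k}\|_{(\ell+1)}\leq\delta
\]
hold together with probability at least $1-3\eps$. On this event, Proposition \ref{crit} and (\ref{trunc}) yield $d_{FM}(\nu_{k,T},\cC_\ell)\leq3\eps$.

Now let $\eps$ tend to zero slowly with $k$, and use (\ref{slow}). We obtain integers $T_k\leq q_k$ such that, with $s_k=T_k/q_k$ and $\nu_k=\nu_{k,T_k}$,
\begin{equation}\label{diag}
d_{FM}(\nu_k,\cC_\ell)\to0\ \mbox{ in probability},\qquad s_k\,\E\|D\mathbb{Y}_k\|^2\to0 .
\end{equation}

\medskip
\noindent{\bf Step 4. Conclusion.} By the chaos expansion,
\[
\E|\mathbb{Y}_k(W^{s_k})-\mathbb{Y}_k(W)|^2\leq2(1-\sqrt{1-s_k})\,\E\|D\mathbb{Y}_k\|^2\to0 .
\]
Since $W^{s_k}$ has the law of $W$, for bounded Lipschitz $\varphi$ and $\psi$ we get
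\[
\E[\varphi(F_k)\psi(\mathbb{Y}_k)]=\E[\nu_k(\varphi)\psi(\mathbb{Y}_k(W))]+o(1).
\]
The pairs $(\nu_k,\mathbb{Y}_k)$ are tight, because $\E\int x^2\nu_k(dx)\leq R_0^2$. Let $(\nu,\mathbb{V})$ be a subsequential limit in law. By (\ref{diag}) and the closedness of $\cC_\ell$, we have $\nu\in\cC_\ell$ almost surely. Passing to the limit gives (\ref{joint}) for Lipschitz test functions, and hence for bounded continuous ones. \qed

\subsection{Proof of Theorem \ref{main}, point 2}

Let $d_p$ be the Wasserstein distance of order $p$. Fix $\eps\in(0,1)$ and an even $p_0\geq4$. It is enough to find $q$ and $F\in\cP_q$ such that
\begin{equation}\label{goal}
d_{p_0}(P_F,\mu)\leq3\eps,\qquad\kappa_\ell(F)\leq\eps,\qquad\|F+q^{-1}LF\|_2\leq\eps .
\end{equation}

\medskip
\noindent{\bf Step 1. Finite mixtures.} Write $\mu=\E\nu$. Apply the law of large numbers to independent copies of $\nu$, and then truncate the series (\ref{Q}). This shows that $\mu$ is within $\eps$, for $d_{p_0}$, of the law of
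\[
U=\sum_{j=1}^J1_{A_j}(N_0)\,Q_j(N).
\]
Here $(A_j)$ is a partition of $\R$, $N_0$ is a standard Gaussian variable independent of $N$, and the $Q_j$ are finite sums of the form (\ref{Q}) in disjoint sets of coordinates.

The weights solve finitely many conditions $\alpha\cdot w=1$, $w_i\geq0$, with integer coefficients. These conditions therefore have a rational solution, and we may take $w_i=r_i/r$ with integers $r_i\geq0$ and $r\geq1$.

Since $\|U\|_p=O(p^{\ell/2})$, there is an even $p\geq p_0$ with $\|U\|_p+2\leq\eps\,p^{(\ell+1)/2}$. Polynomials are dense in the Gaussian $L^p$ space. Hence there are polynomials $b_j$, of degree at most some $b$, such that $U'=\sum_jb_j(N_0)Q_j(N)$ satisfies $\|U'-U\|_p\leq\eps$.

\medskip
\noindent{\bf Step 2. Realization.} Take independent standard Gaussian coordinates $\xi_0,\xi_{i,a}$ of $W$. For integers $K,n\geq1$, put
\[
G^i_n=\frac1{\sqrt n}\sum_{a=1}^nh_{Kr_i+1}(\xi_{i,a}),\qquad F^{(n)}=\sum_jb_j(\xi_0)\,Q_j\big((G^i_n)_i\big).
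\]
Then $F^{(n)}\in\cP_q$ with $q=Kr+\ell+b$. For fixed $K$, the central limit theorem and hypercontractivity give $d_p(P_{F^{(n)}},P_{U'})\to0$.

The classes $[G^i_n]\in\bG_{Kr_i+1}$ are orthonormal. By (\ref{herm}), each term $h_\alpha((G^i_n)_i)$ is asymptotically in $\cH_{Kr+|\alpha|}$. So $F^{(n)}$ is asymptotically in $\cH_{Kr}\oplus\cdots\oplus\cH_q$, and
\[
\lim_\cU\|F^{(n)}+q^{-1}LF^{(n)}\|_2\leq\frac{\ell+b}{q}\,\|U'\|_2 .
\]
Choose $K$ so that the right-hand side is smaller than $\eps$. Then a suitable large $n$ gives (\ref{goal}). \qed

\subsection{A counter-example}

Corollary \ref{cor2} is false if the sequence is only assumed to be bounded in $L^2(\Omega)$. Let $C_k=\sqrt2\cos(\sqrt k\,N_1)$. Then $\|J_nC_k\|_2^2=2e^{-k}k^n/n!$ for even $n$, and $J_nC_k=0$ for odd $n$. Let $F_k$ be the projection of $C_k$ on $\cP_{q_k}$, with $q_k=\lfloor k+k^{2/3}\rfloor$.

The Poisson law of mean $k$ has variance $k$. Hence $\|F_k-C_k\|_2\to0$ and $(F_k)$ is asymptotically pure. Its limit in law is $\sqrt2\cos\Theta$, with $\Theta$ uniform on $[0,2\pi]$. This variable is bounded and nonzero, so its law is not a mixture of laws of $\cC_\ell$ for any $\ell$.

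\section{Applications}

In the first two applications, we say that a law is \emph{attainable} if it is the limit of an asymptotically pure sequence bounded in every $L^p(\Omega)$. This includes all limits, with moments, of multiple integrals of arbitrary orders.

\subsection{Laws that are not attainable}

\begin{prop}
Let $P_U$ be attainable.
\begin{enumerate}
\item If $\liminf_{p\to\infty}\|U\|_p/\sqrt p=0$, then $U=0$.
\item If $\liminf_{p\to\infty}\|U\|_p/p=0$, then $U$ has the law of $\sigma Z$, where $Z\sim N(0,1)$ and $\sigma\geq0$ is independent of $Z$.
\item If $U$ satisfies (\ref{tail}) for some $a>0$, then $P_U$ is absolutely continuous on $\R\setminus\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
As in Corollary \ref{cor2}, $\kappa_\ell(U)=0$ implies (\ref{H}). Points 1 and 2 are therefore the cases $\ell=0$ and $\ell=1$ of Theorem \ref{main}. Point 3 holds because every nonconstant Gaussian polynomial has a density \cite{Sh}.
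\end{proof}

Thus no choice of orders produces a centered Bernoulli, uniform, Beta, semicircular or Poisson limit with convergence of moments.

\subsection{Gamma limits and asymptotic independence}

Let $\gamma_a$ have density $x^{a-1}e^{-x}/\Gamma(a)$ on $(0,\infty)$. For bounded orders, the restriction on $a$ below can be deduced from \cite{HMP,A}.

\begin{prop}
The law of $U=\gamma_a-a$ is attainable if and only if $2a$ is an integer. In this case, let $(F_k)$ be any sequence that attains it, and let $\mathbb{Y}_k$ satisfy (\ref{slow}) and converge in law to $\mathbb{V}$. Then $(F_k,\mathbb{Y}_k)$ converges in law to $P_U\otimes P_{\mathbb{V}}$.
\end{prop}

\begin{proof}
If $2a$ is an integer, $U$ has the law of $\frac12\sum_{i\leq2a}(N_i^2-1)\in\cH_2$. Conversely, let $(F_k)$ attain $P_U$. Theorem \ref{main} applies with $\ell=2$ to every subsequential limit of $(F_k,\mathbb{Y}_k)$. Almost surely, $\nu$ is carried by $[-a,\infty)$ and integrates $e^{\theta x}$ for all $\theta\in(0,1)$.

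Fix such a realization, and write it as the law of a variable $Q$ of the form (\ref{Q}). Given the other coordinates, $Q$ is affine in the coordinates of weight one. Since it is bounded below, it does not depend on them. In particular, it has no linear term. So $Q$ has the law of $\sum\lambda_i(N_i^2-1)$. The lower bound gives $\lambda_i\geq0$ and $\sum\lambda_i\leq a$, and the exponential moments give $\lambda_i\leq1/2$.

The function $g(\lambda)=-\frac\lambda2-\frac12\log(1-\lambda)$ is strictly convex and vanishes at $0$. Hence
\[
\log\int e^{x/2}\nu(dx)=\sum_ig(\lambda_i)\leq2g(1/2)\sum_i\lambda_i\leq2a\,g(1/2)=\log\E e^{U/2}.
\]
Since $\E\nu=P_U$, equality holds almost surely. This forces $\lambda_i\in\{0,1/2\}$ and $\sum\lambda_i=a$. So $2a$ is an integer and $\nu=P_U$ almost surely. Independence follows from (\ref{joint}).
\end{proof}

\subsection{Spherical harmonics in high dimension}

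Meckes \cite{Me} constructed particular spherical harmonics whose values are nearly Gaussian. Theorem \ref{one} shows that this holds for every harmonic of moderate degree whose maximum is not too large.

\begin{prop}
Let $Y$ be a real spherical harmonic of degree $q\geq1$ on $S^{n-1}$, and let $\Theta$ be uniform on $S^{n-1}$. Assume $\E Y(\Theta)^2=1$. Then, for $Z\sim N(0,1)$,
\[
d_W(Y(\Theta),Z)\leq C\left(\frac{q^2\sqrt{\log2q}}{n}\,\|Y\|_\infty+\frac q{\sqrt n}\right).
\]
\end{prop}

\begin{proof}
We may assume $n\geq4q^2$. Put $\Theta=X/|X|$ and $R=|X|^q/\||X|^q\|_2$. Then $F=R\,Y(\Theta)$ is a homogeneous harmonic polynomial in $X$. Hence $F\in\cH_q$, and $\E F^2=1$.

The function $\chi(s)=\log\E|X|^s$ satisfies
\[
0\leq\chi''(s)=\sum_{j\geq0}(n+s+2j)^{-2}\leq1/n\qquad\mbox{for }s\geq0 .
\]
So the derivative of $\chi(s)/s$ lies in $[0,1/(2n)]$. This gives $\|R\|_p\leq e^{q^2p/(2n)}$ and $\E R\geq e^{-q^2/(2n)}$. Thus $\|R-1\|_2\leq q/\sqrt n$, and $d_W(Y(\Theta),F)\leq q/\sqrt n$.

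Taking an even $p\in[n/q^2,2n/q^2]$ gives $\kappa_1(F)\leq e\,q^2\|Y\|_\infty/n$. Apply Corollary \ref{cor1}.
\end{proof}

For fixed $q$, the condition $\|Y\|_\infty=o(n)$ thus implies asymptotic normality. It cannot be replaced by $O(n)$: the normalized harmonic $\sqrt{n(n+2)}\,x_1x_2$ has maximum of order $n$ and converges in law to $N_1N_2$.

\section{Appendix: Wiener chaos and Malliavin operators}

Proofs of the facts below can be found in \cite{Ja,NP}. Let $W$ be an isonormal process over an infinite-dimensional real separable Hilbert space $H$. The multiple integral $I_m$ maps the symmetric tensors $H^{\odot m}$ onto $\cH_m$, with $\E[I_m(f)I_m(g)]=m!\langle f,g\rangle$. We write $J_m$ for the orthogonal projection on $\cH_m$.

Let $h_m$ be the Hermite polynomial of degree $m$, with positive leading coefficient and norm one for the standard Gaussian law. For a finitely supported multi-index $\alpha$, put $h_\alpha(x)=\prod h_{\alpha_i}(x_i)$, $|\alpha|=\sum\alpha_i$ and $\alpha!=\prod\alpha_i!$. We write $e_i$ for the $i$th unit multi-index.

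The contraction $f\otimes_cg$ pairs $c$ slots of $f$ with $c$ slots of $g$, and $\|f\otimes_cg\|\leq\|f\|\|g\|$. A tilde denotes symmetrization. The product formula states that $I_a(f)I_b(g)$ is the sum, over all partial matchings between the slots of $f$ and those of $g$, of the multiple integrals of the contracted tensors.

Hypercontractivity states that $\|F\|_p\leq(p-1)^{q/2}\|F\|_2$ for $F\in\cP_q$ and $p\geq2$. With the Paley-Zygmund inequality, it implies that a tight sequence in $\cP_q$ is bounded in every $L^p(\Omega)$.

The Malliavin derivative is $D$, with domain $\mathbb{D}^{1,2}$. The Ornstein-Uhlenbeck generator and semigroup are $L=-\sum mJ_m$ and $P_t=\sum e^{-mt}J_m$. We have
\[
\E\langle DF,DG\rangle=-\E[F\,LG],\qquad\Var F=2\int_0^\infty\E\|DP_tF\|^2dt,
\]
and Mehler's formula reads $P_tF(W)=\E'F(e^{-t}W+\sqrt{1-e^{-2t}}\,W')$. Stroock's formula states that $J_mF=I_m(\E D^mF)/m!$. Applied with respect to $W'$ in Mehler's formula, it gives, for scalar or vector-valued polynomials,
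\begin{equation}\label{square}
P_t(|F|^2)=\sum_{j\geq0}\frac{(1-e^{-2t})^j}{j!}\,\|P_tD^jF\|^2 .
\end{equation}
Finally, $d_{TV}$ is the total variation distance, and $d_W=d_1$ is the Wasserstein distance.

\end{document}
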